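\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\IM}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Homotopy classes of Lipschitz maps]{The number of homotopy classes of Lipschitz maps from a three-manifold to the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantitative homotopy theory, Hopf invariant, Lipschitz constant, helicity, thermodynamic limits}

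\begin{document}

\begin{abstract}
We consider maps from a closed oriented Riemannian three-manifold to the unit two-sphere whose Lipschitz constant is at most $L$. As $L\to\infty$, we determine the leading term, including its coefficient, of the largest Hopf invariant of such maps and of the number of homotopy classes that they represent. Since Gromov's work of 1978 these quantities have been known only up to bounded factors. The coefficients are given by one universal constant, defined by a planar problem, and by convex constraints on closed two-forms. The proof rests on a way of gluing maps that loses almost nothing in the Lipschitz constant.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Given compact Riemannian manifolds $X$ and $Y$, let $N(L)$ be the number of homotopy classes of maps $X\to Y$ that have an $L$-Lipschitz representative. The problem of finding the asymptotic behavior of $N(L)$ was raised by Gromov \cite{Gr78, Gr99} and is one of the starting points of quantitative homotopy theory. We refer to \cite{Pa} for a recent survey.

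For maps from an $n$-manifold to $S^n$, the only invariant is the degree. It is the integral of a local quantity, and its largest value is governed by the volume of the domain \cite[Chapter~2]{Gr99}. The first nonlocal case is the Hopf invariant of maps $S^3\to S^2$. Gromov showed that its largest value among $L$-Lipschitz maps lies between $cL^4$ and $CL^4$. Guth determined how these bounds depend on the metric when the domain is an ellipsoid \cite{Gu1}, and used the corresponding invariant of a general three-manifold, the \emph{Hopf size}, to study maps to hyperbolic manifolds \cite{Gu2}.

Gromov suggested that $N(L)$ always grows like an integer power of $L$. Manin and Weinberger \cite{MW} proved a polynomial upper bound for simply connected targets, but found an example with growth $L^8\log L$. The order of growth of the homotopy groups of many further spaces is obtained in \cite{Ma, BM}. All these results hold up to multiplicative constants. An exact result concerns the Hopf fibration, which minimizes the Lipschitz constant in its homotopy class \cite{DGS}. To our knowledge, it has remained open whether $N(L)/L^4$ has a limit, even for maps $S^3\to S^2$ between round spheres.

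In this paper we find an asymptotic equivalent of $N(L)$ when $Y=S^2$ and $X$ is any closed oriented Riemannian three-manifold. The difficulty is that the Lipschitz constant is a supremum. The usual constructions produce a map cell by cell and lose a fixed factor where the cells meet. This loss affects the leading term, however small the volume of the region where it occurs.

\subsection{The growth function and main results}
Let $M$ be a closed, connected and oriented Riemannian three-manifold. Let $\omega$ be the area form of the unit sphere $S^2$ divided by $4\pi$. A map $f:M\to S^2$ pulls the generator of $H^2(S^2;\Z)$ back to a class $\xi(f)\in H^2(M;\Z)$. The \emph{helicity} \cite{Ar} of a bounded exact two-form $\beta=d\alpha$ is
$$\Hel(\beta)=\int_M\alpha\wedge\beta\,,$$
which does not depend on the primitive $\alpha$. If $\xi(f)$ is a torsion class, then $f^*\omega$ is exact, and the Hopf invariant of $f$ is the homotopy invariant $H(f)=\Hel(f^*\omega)$.

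Our formulas involve a universal constant. With $Q_R=[-R/2,R/2]^2$, put
\begin{equation}\label{eq-sigma}
a(R)=\sup\Big\{\int_{Q_R}u^*\omega~:~u\in C^\infty(Q_R;S^2),\ |du|\le1\Big\}\,,\qquad
\sigma=\lim_{R\to\infty}\frac{a(R)}{R^2}\,.
\end{equation}
The limit exists and $0<\sigma<\frac1{4\pi}$ (Lemma~\ref{lem-sigma}). The geometry of $M$ enters through the positive numbers
\begin{equation}\label{eq-h}
h_\pm=\sup\{\pm\Hel(\beta)~:~\beta\text{ exact},\ \|\beta\|_\infty\le1\}\,,
\end{equation}
and through the comass norm on $H^2(M;\R)$,
$$\|\xi\|=\inf\{\|\beta\|_\infty~:~\beta\text{ closed},\ [\beta]=\xi\}\,.$$
Let $T$ be the torsion subgroup of $H^2(M;\Z)$. Then $\Gamma=H^2(M;\Z)/T$ is a lattice in $H^2(M;\R)$, whose rank is the Betti number $b_1$. If $b_1\ge1$, we denote by $v$ the volume of the unit ball of $\|\cdot\|$, normalized so that $\Gamma$ has covolume one.

\begin{thm}\label{thm-count}
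Let $N(L)$ be the number of homotopy classes of maps $M\to S^2$ that have an $L$-Lipschitz representative. As $L\to\infty$,
$$
N(L)\sim|T|\times
\begin{cases}
(h_++h_-)\,\sigma^2L^4&\text{if }b_1=0\,,\\[3pt]
\big(h_++h_-+\tfrac12v^2\big)\,\sigma^2L^4&\text{if }b_1=1\,,\\[3pt]
\dfrac{24}{\pi^2}\,v\,\sigma^2L^4\log L&\text{if }b_1=2\,,\\[8pt]
\dfrac{2\zeta(b_1-1)}{\zeta(b_1)}\,v\,\sigma^{b_1}L^{2b_1}&\text{if }b_1\ge3\,,
\end{cases}
$$
where $\zeta$ is the Riemann zeta function.
\end{thm}

The main input is a description of the Hopf invariants that can be reached.

\begin{thm}\label{thm-hopf}
Let $\xi\in T$. Then
$$\lim_{L\to\infty}L^{-4}\sup\{\pm H(f)~:~\xi(f)=\xi,\ \Lip f\le L\}=\sigma^2h_\pm\,.$$
Furthermore, if $\eta>0$ and $L$ is sufficiently large, every map $f$ with $\xi(f)=\xi$ and
$$-(\sigma^2h_--\eta)L^4\le H(f)\le(\sigma^2h_+-\eta)L^4$$
is homotopic to an $L$-Lipschitz map.
\end{thm}

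The two-form $f^*\omega$ records the direction and the density of the fibers of $f$. The next theorem identifies all its possible limits.

\begin{thm}\label{thm-weak}
Let $L_j\to\infty$ and let $\beta$ be a bounded two-form on $M$. The following are equivalent.
\begin{enumerate}
\item There are smooth maps $f_j:M\to S^2$ with $\Lip f_j\le L_j$ and $L_j^{-2}f_j^*\omega\wto\beta$.
\item The form $\beta$ is closed and $|\beta|\le\sigma$ almost everywhere.
\end{enumerate}
\end{thm}

\begin{rem}
For the unit sphere $S^3$ we have $h_\pm=\pi^2$, so $N(L)\sim2\pi^2\sigma^2L^4$. In this case we also show, in Section~\ref{sec-add}, that the fibers of nearly extremal maps align on average with a Hopf fibration. For the torus $\R^3/\Z^3$ we have $v=4\pi/3$, so $N(L)\sim\frac{4\pi^3}{9\zeta(3)}\sigma^3L^6$.
\end{rem}

\begin{rem}
The Hopf size of \cite{Gu2} is the supremum of $|H(f)|/(\Lip f)^4$ over all nonconstant maps with $\xi(f)\in T$. Theorem~\ref{thm-hopf} and the pointwise bound $|f^*\omega|\le(\Lip f)^2/4\pi$ place it between $\sigma^2\max(h_+,h_-)$ and $(4\pi)^{-2}\max(h_+,h_-)$.
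\end{rem}

\begin{rem}
The orders of growth in Theorem~\ref{thm-count} can be found from Gromov's estimates and the counting argument of \cite[Section~3]{MW}, where a logarithm arises from the same sum of greatest common divisors. What is new is the existence and the value of the coefficients. We do not have a closed expression for $\sigma$. Nor do we treat the Hopf invariant in higher dimensions, where we do not know that the analogue of the constraint $|\beta|\le\sigma$ is convex.
\end{rem}

Let us describe the proof and the origin of its ingredients. The bound $|\beta|\le\sigma$ comes from restricting a map to planes orthogonal to the mean direction of its fibers. For the converse, we place planar near-maximizers in small cells and view them, after a change of gauge, as sections of a bundle with prescribed curvature. This reduction of a three-dimensional problem to a planar thermodynamic limit, by slicing and by pasting in small cells, is used for the Ginzburg-Landau functional in \cite[Sections~2.2 and~4]{FK}. Between the cells we remove the zeros of the section by a simple version of Donaldson's perturbation argument \cite{Do}. This multiplies the derivative by a fixed factor, as do the extension procedures of \cite{CDMW, Ma}.

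The factor is then removed by composing with a self-map of $M$. This map is close to the identity, has Lipschitz constant close to one, and has a very small derivative at every point that it sends between the cells. For this to be possible, the walls between the cells have to be corrugated at many scales. Similar maps occur in the study of purely unrectifiable sets \cite{ACP, Ba}. We give a direct construction, in which the walls also separate $M$ into small pieces.

The limiting problems are studied in Section~\ref{sec-lim}, and the upper bounds are proved in Section~\ref{sec-apriori}. Section~\ref{sec-glue} contains the gluing construction. The three theorems are proved in Section~\ref{sec-proofs}. Section~\ref{sec-add} deals with surfaces and with the round sphere.

\medskip
\paragraph{\it Remark on notation:}
\begin{itemize}
\item Linear maps carry the operator norm. Forms carry the Euclidean norm, which in dimension three is the comass. The arrow $\wto$ denotes weak-$*$ convergence in $L^\infty$.
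\item $D(x,\rho)$ is the open geodesic ball with center $x$ and radius $\rho$.
\item The letters $c$ and $C$ stand for positive constants, which need not be the same at each occurrence.
\item We write $A(L)\sim B(L)$ if $A(L)/B(L)\to1$.
\end{itemize}

\section{The limiting problems}\label{sec-lim}

\subsection{Two-dimensional limiting problem}

\begin{lem}\label{lem-sigma}
The limit in \eqref{eq-sigma} exists and equals $\inf_{R>0}a(R)/R^2$. Moreover, $0<\sigma<\frac1{4\pi}$.
\end{lem}
\begin{proof}
Clearly $0\le a(R)\le R^2/4\pi$. Fix $R_0>0$. The square $Q_R$ is the union of $\lfloor R/R_0\rfloor^2$ squares of side $R_0$ and of a set of area at most $2RR_0$. Hence
$$a(R)\le\frac{R^2}{R_0^2}\,a(R_0)+\frac{RR_0}{2\pi}\,,$$
so that $\limsup_{R\to\infty}a(R)/R^2\le a(R_0)/R_0^2$. This gives the first assertion.

On a sufficiently large square there is a smooth map with $|du|\le1$ that is constant near the boundary and has degree one. Repeating it periodically shows that $\sigma>0$.

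If $\sigma=1/4\pi$, then $a(1)=1/4\pi$. A maximizing sequence for $a(1)$ has a uniform limit point $u$, which is $1$-Lipschitz. By weak continuity of Jacobians, $\int_{Q_1}u^*\omega=1/4\pi$, so $du$ is an orientation preserving isometry almost everywhere. Then $u$ satisfies the Cauchy-Riemann equations, and is therefore a smooth local isometry from the plane to the sphere. This is impossible.
\end{proof}

No boundary condition is imposed in \eqref{eq-sigma}. As a result, near-maximizers are automatically equidistributed.

\begin{lem}\label{lem-planar}
Let $0\le b\le\sigma$. For $L>0$ there are smooth maps $v_L:Q_1\to S^2$ and one-forms $\mu_L$, smooth in the interior of $Q_1$, such that
$$|dv_L|\le(b/\sigma)^{1/2}L\,,\qquad v_L^*\omega=bL^2\,dx_1\wedge dx_2+d\mu_L\,,$$
and $\|\mu_L\|_\infty=o(L^2)$ as $L\to\infty$.
\end{lem}
\begin{proof}
If $b=0$, take a constant map. The other cases reduce to $b=\sigma$ on replacing $L$ by $(b/\sigma)^{1/2}L$. Choose an admissible map $u_L$ in \eqref{eq-sigma} with $\int_{Q_L}u_L^*\omega\ge a(L)-1$. Put $v_L(x)=u_L(Lx)$ and write $v_L^*\omega=L^2g_L\,dx_1\wedge dx_2$. The functions $g_L$ are uniformly bounded.

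On a subsquare of side $\ell$, the integral of $g_L$ is at most $L^{-2}a(\ell L)$, which tends to $\sigma\ell^2$. Hence every weak-$*$ limit point $g$ of $g_L$ satisfies $g\le\sigma$. It also satisfies $\int_{Q_1}g=\sigma$. Thus $g_L\wto\sigma$.

Let $P_L$ be the convolution of $\frac1{2\pi}\log|x|$ with $(g_L-\sigma)\mathbf 1_{Q_1}$. The gradients $\nabla P_L$ are equicontinuous and tend to zero pointwise, hence uniformly on $Q_1$. We take $\mu_L=L^2(\partial_1P_L\,dx_2-\partial_2P_L\,dx_1)$.
\end{proof}

\subsection{Three-dimensional limiting problem}

\begin{lem}\label{lem-hel}\
\begin{enumerate}
\item If $\beta_j$ are bounded exact two-forms and $\beta_j\wto\beta$, then $\beta$ is exact and $\Hel(\beta_j)\to\Hel(\beta)$.
\item Every bounded closed two-form $\beta$ is the weak-$*$ limit of smooth cohomologous forms $\beta_j$ with $\limsup\|\beta_j\|_\infty\le\|\beta\|_\infty$.
\item We have $0<h_\pm<\infty$.
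\end{enumerate}
\end{lem}
\begin{proof}
Exact forms are the closed forms orthogonal to the harmonic ones, so $\beta$ is exact in (1). If $G$ is the Green operator of the Hodge Laplacian $\Delta\ge0$, an exact form $\beta$ has the primitive $d^*G\beta$. The operator $d^*G$ is compact on $L^2$. This gives (1) and $h_\pm<\infty$.

For (2), take $\beta_j=e^{-\Delta/j}\beta$. The Weitzenb\"ock formula and the maximum principle give $\|\beta_j\|_\infty\le e^{C/j}\|\beta\|_\infty$.

Finally, there are smooth maps that are constant outside a ball in $M$ and have Hopf invariant $\pm1$. Hence $h_\pm>0$.
\end{proof}

We will use Pontryagin's classification \cite{Po} of maps $M\to S^2$; see also \cite{CRS, AK}. The group $\pi_3(S^2)=\Z$ acts on $[M,S^2]$ in the following way. Deform $f$ so that it is constant on a ball, and replace it there by a map with the same boundary value and Hopf invariant $n$. The resulting class is written $[f]+n$. Let $d(\xi)$ be the largest integer dividing the image of $\xi$ in $\Gamma$, with $d(\xi)=0$ for $\xi\in T$.

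\begin{thm}[Pontryagin]\label{thm-pont}
For each $\xi\in H^2(M;\Z)$, the classes $[f]$ with $\xi(f)=\xi$ form one nonempty orbit of this action, with stabilizer $2d(\xi)\Z$.
\end{thm}

If $\xi\in T$, then $H([f]+n)=H(f)+n$. So in this case $H$ maps the orbit bijectively onto a coset of $\Z$ in $\R$.

\section{A priori estimates}\label{sec-apriori}

\begin{prop}\label{prop-slice}
Let $f_j:M\to S^2$ be smooth, with $\Lip f_j\le L_j\to\infty$. If $L_j^{-2}f_j^*\omega\wto\beta$, then $\beta$ is closed and $|\beta|\le\sigma$ almost everywhere.
\end{prop}
\begin{proof}
A weak limit of closed forms is closed. Let $y$ be a Lebesgue point of $\beta$. Choose normal coordinates at $y$ in which $\beta(y)=|\beta(y)|\,dx_1\wedge dx_2$. On the cube $Q_\ell\times[-\ell/2,\ell/2]$, the Euclidean norm of $df_j$ is at most $(1+C\ell)L_j$. After rescaling, each horizontal slice is admissible in \eqref{eq-sigma}, so
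$$\int_{Q_\ell}f_j(\cdot,x_3)^*\omega\le a\big((1+C\ell)\ell L_j\big)\qquad\text{for }|x_3|\le\ell/2\,.$$
We integrate in $x_3$, divide by $\ell^3L_j^2$ and let $j\to\infty$. This shows that the mean value of the component $\beta_{12}$ over the cube is at most $(1+C\ell)^2\sigma$. Letting $\ell\to0$ gives $|\beta(y)|\le\sigma$.
\end{proof}

\begin{cor}\label{cor-upper}
Let $\eta>0$. If $L$ is sufficiently large, every $L$-Lipschitz map $f:M\to S^2$ satisfies $\|\xi(f)\|\le(\sigma+\eta)L^2$. If $\xi(f)\in T$, it also satisfies $\pm H(f)\le(\sigma^2h_\pm+\eta)L^4$.
\end{cor}
\begin{proof}
Suppose that one of the bounds fails along a sequence $f_j$, with $L_j\to\infty$. By mollifying, we may assume that $f_j$ is smooth and $\Lip f_j\le L_j+1$. A subsequence of $L_j^{-2}f_j^*\omega$ converges weakly-$*$ to a closed form $\beta$, and $|\beta|\le\sigma$ by Proposition~\ref{prop-slice}. Then $L_j^{-2}\xi(f_j)\to[\beta]$ in $H^2(M;\R)$, and $\|[\beta]\|\le\sigma$. If the classes $\xi(f_j)$ are torsion, Lemma~\ref{lem-hel} gives $\pm L_j^{-4}H(f_j)\to\pm\Hel(\beta)\le\sigma^2h_\pm$. In either case we reach a contradiction.
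\end{proof}

\section{Gluing maps defined in small cells}\label{sec-glue}

\subsection{Compressing the walls}
An \emph{$r$-chain} in a set $Z\subset M$ is a finite sequence of points of $Z$ in which consecutive points are at distance at most $r$. Two points lie in the same \emph{$r$-component} of $Z$ if an $r$-chain in $Z$ joins them. Distinct $r$-components are at distance at least $r$, so there are finitely many of them. In the next lemma, the components of $Z$ are the cells and $M\setminus Z$ is the union of the walls. It is important that $r_0$ does not depend on $s$.

\begin{lem}\label{lem-compress}
For every $\eps\in(0,1)$ there exist $r_0\in(0,1)$ and $s_0>0$ with the following property. For every $s\in(0,s_0)$ there are a smooth map $\Phi:M\to M$ and a set $Z\subset M$ such that:
\begin{enumerate}
\item $\dist(\Phi(x),x)\le s$ and $|d\Phi(x)|\le1+\eps$ for all $x\in M$;
\item $|d\Phi(x)|\le\eps$ whenever $\Phi(x)\notin Z$;
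\item every $r_0s$-component of $Z$ has diameter at most $s$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $\Phi$ will be a composition of many maps, acting at smaller and smaller scales. Each of them contracts a family of thin slabs by the factor $\frac12$ in the normal direction.

\medskip
{\it Step~1. The directions.}
Cover $M$ by compact sets $K_1,\dots,K_m$, where $K_p$ lies in a coordinate chart $U_p$. Choose $\chi_p\in C_c^\infty(U_p;[0,1])$ equal to $1$ near $K_p$. In the coordinates of $U_p$, define
$$h_{p,t}=x_1+tx_2+t^2x_3\,,\qquad\nu_{p,t}=\frac{\nabla h_{p,t}}{|\nabla h_{p,t}|}\,,\qquad t=1,\dots,9\,.$$
By the Vandermonde formula, any three of these nine functions form a coordinate system on $U_p$. This system is bi-Lipschitz on $K_p$.

For $y\in K_p$, consider on $T_yM$ the product, taken in decreasing order of $t$, of the nine contractions
\begin{equation}\label{eq-block}
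I-a_t\,\nu_{p,t}(y)\otimes\nu_{p,t}(y)\,,\qquad a_t\in[0,\tfrac12]\,,
\end{equation}
where at least three of the $a_t$ equal $\frac12$. A vector whose length is preserved by the product is fixed by each factor. It is then orthogonal to three independent vectors, so it is zero. By compactness, all such products have norm at most some $\theta<1$.

Fix $q$ with $\theta^q\le\eps/2$, and put $n=9qm$. We form a list $h_1,\dots,h_n$ by writing the block $(h_{1,1},\dots,h_{1,9})$ $q$ times, then the block $(h_{2,1},\dots,h_{2,9})$ $q$ times, and so on. The compact set, the cut-off and the unit vector field that belong to $h_j$ are denoted by $K^j$, $\chi^j$ and $\nu^j$. In the rest of the proof, $c\le1\le C$ depend only on the charts and the cut-offs.

\medskip
{\it Step~2. The map $\Phi$.}
Fix $\delta\in(0,\frac12)$ with $(1+\delta)^n\le1+\eps/4$. Choose $\tau\in(0,\frac14)$ and a smooth $1$-periodic function $\psi$ such that
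$$|\psi|\le1\,,\qquad-\tfrac12\le\psi'\le\delta\,,\qquad\psi(t)=-t/2\quad\text{for }|t|\le\tau\,.$$
Let $\lambda\in(0,\frac12)$ be small in terms of $\tau$, $c$ and $C$. The number $s_0$ is chosen last. Put $\ell_j=\lambda^js$ and
$$\Phi_j(x)=\exp_x\Big(\ell_j\,\psi\big(h_j(x)/\ell_j\big)\,\chi^j(x)\,\frac{\nabla h_j(x)}{|\nabla h_j(x)|^2}\Big)\,,\qquad\Phi=\Phi_n\circ\dots\circ\Phi_1\,,$$
where $\Phi_j$ is the identity outside $\supp\chi^j$.

Fix $x\in M$, and write $y_0=x$, $y_j=\Phi_j(y_{j-1})$ and $y=y_n=\Phi(x)$. Since $\Phi_j$ moves points by at most $C\ell_j$, we have
\begin{equation}\label{eq-move}
\dist(y_j,y)\le2C\lambda\ell_j\le s\,,\qquad0\le j\le n\,.
\end{equation}
In normal coordinates at $y$,
$$d\Phi_j(y_{j-1})=I-a_j\,\nu^j(y)\otimes\nu^j(y)+O(s)\,,\qquad
a_j=-\chi^j(y_{j-1})\,\psi'\big(h_j(y_{j-1})/\ell_j\big)\in[-\delta,\tfrac12]\,,$$
uniformly in $x$. The middle term is absent if $y_{j-1}\notin\supp\chi^j$. Let $P$ be the product, in decreasing order of $j$, of the contractions $I-\max(a_j,0)\,\nu^j(y)\otimes\nu^j(y)$. Replacing each $a_j$ by $\max(a_j,0)$ changes the product by at most $(1+\delta)^n-1$. Hence, for small $s$,
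\begin{equation}\label{eq-dPhi}
|d\Phi(x)|\le|P|+\eps/2\,.
\end{equation}
Together with \eqref{eq-move}, this proves (1).

\medskip
{\it Step~3. The set $Z$.}
Define the families of slabs
$$G_j=\{y\in K^j~:~\dist(h_j(y)/\ell_j,\Z)<\tau/4\}\,.$$
We claim that $a_j=\frac12$ if $y=\Phi(x)\in G_j$. By \eqref{eq-move}, $\chi^j(y_{j-1})=1$ when $s$ is small. With $\phi(t)=t+\psi(t)$, Taylor's formula and \eqref{eq-move} give
$$\Big|\frac{h_j(y)}{\ell_j}-\phi\Big(\frac{h_j(y_{j-1})}{\ell_j}\Big)\Big|\le C(\lambda+s)\le\frac\tau4\,.$$
The function $\phi$ is increasing, commutes with integer translations, and maps $[-\tau,\tau]$ onto $[-\tau/2,\tau/2]$. So $h_j(y_{j-1})/\ell_j$ lies within $\tau$ of an integer, and the claim follows.

For $1\le i\le n/3$, the indices $3i-2$, $3i-1$, $3i$ belong to the same block. Put
$$Z_i=K^{3i}\setminus(G_{3i-2}\cup G_{3i-1}\cup G_{3i})\,,\qquad Z=\bigcup_iZ_i\,.$$
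Suppose that $y\notin Z$, and choose $p$ with $y\in K_p$. Each of the $q$ blocks belonging to $K_p$ consists of three triples, and each triple contains an index $j$ with $y\in G_j$. Each of these blocks therefore contributes to $P$ a product of the form \eqref{eq-block}. Thus $|P|\le\theta^q\le\eps/2$, and (2) follows from \eqref{eq-dPhi}.

\medskip
{\it Step~4. The components of $Z$.}
We argue as in the finite union theorem for asymptotic dimension \cite{BD}. The integer parts of the three functions $h_j/\ell_j$, $3i-2\le j\le3i$, divide $Z_i$ into boxes. Each box has diameter at most $C\ell_{3i-2}$, and distinct boxes are at distance at least $c\tau\ell_{3i}$. We fix these values of $c$ and $C$ and put
$$r=\tfrac14c\tau\ell_n\,,\qquad\rho_i=2C\ell_{3i-2}\quad(1\le i\le n/3)\,,\qquad\rho_{n/3+1}=0\,.$$
If $\lambda$ is small, then $\rho_1\le s$ and
\begin{equation}\label{eq-sep}
\rho_{i+1}+2r<c\tau\ell_{3i}\,,\qquad1\le i\le n/3\,.
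\end{equation}
We show by downward induction on $i$ that every $r$-chain in $\bigcup_{k\ge i}Z_k$ has diameter at most $\rho_i$. If the chain avoids $Z_i$, the induction hypothesis applies. Otherwise, it applies to each part of the chain that avoids $Z_i$. Two successive visits to $Z_i$ are then at distance at most $\rho_{i+1}+2r$, so by \eqref{eq-sep} they lie in the same box. The whole chain stays within $\rho_{i+1}+r$ of this box. Its diameter is at most $C\ell_{3i-2}+2(\rho_{i+1}+r)\le\rho_i$.

The case $i=1$ gives (3), with $r_0=c\tau\lambda^n/4$.
\end{proof}

\subsection{Filling the walls}
We identify $S^2$ with $\C P^1$ and write $\Pi:S^3\to S^2$, $z\mapsto[z]$, for the Hopf fibration. With $\langle z,w\rangle=\bar z_1w_1+\bar z_2w_2$, we have
$$\Pi^*\omega=d\vartheta\,,\qquad\vartheta=\frac1{2\pi}\IM\langle z,dz\rangle\,.$$
The differential of $\Pi$ vanishes along the fibers and doubles the length of vectors orthogonal to them.

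Let $E\to M$ be a Hermitian line bundle with a unitary connection, written locally as $\nabla=d-2\pi iA$. We call $B=dA$ its curvature. A unit section $z$ of $E\oplus E$ defines a map $F=[z]:M\to S^2$ and an isomorphism of $E$ with $F^*\mathcal O(1)$. From the formulas above,
\begin{equation}\label{eq-section}
\xi(F)=c_1(E)\,,\qquad|dF|\le2|\nabla z|\,,\qquad F^*\omega=B+\frac1{2\pi}\,d\IM\langle z,\nabla z\rangle\,.
\end{equation}
The real rank of $E\oplus E$ exceeds the dimension of $M$, so the zeros of a section can be removed. We need a quantitative form of this fact.

\begin{lem}\label{lem-zeros}
There exist constants $C_*$ and $L_0$, depending only on $M$, such that the following holds for $L\ge L_0$. Suppose that $|B|\le L^2$, and let $w$ be a smooth section of $E\oplus E$ with $|w|\le1$ and $|\nabla w|\le L$. Then there is a smooth unit section $z$ with $|\nabla z|\le C_*L$, such that $z(x)=w(x)$ whenever $|w|=1$ on $D(x,3/L)$.
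\end{lem}
\begin{proof}
Take a maximal $1/L$-separated set of points $p\in M$. The balls $D(p,1/L)$ cover $M$. The points can be colored with $k$ colors, $k$ independent of $L$, so that balls $D(p,2/L)$ of the same color are disjoint. We retain only the points $p$ for which $|w|\ne1$ somewhere in $D(p,1/L)$. Let $X_i$ be the union of $\{|w|=1\}$ and of the retained balls $D(p,1/L)$ of colors $1,\dots,i$. Then $X_k=M$.

Starting from $w_0=w$ and $c_0=\Lambda_0=1$, we construct sections $w_i$ and positive constants $c_i\le c_{i-1}/2$ and $\Lambda_i$, the constants depending only on $M$, such that
$$|w_i-w_{i-1}|\le\tfrac12c_{i-1}\,,\qquad|\nabla w_i|\le\Lambda_iL\,,\qquad|w_i|\ge c_i\ \text{ on }X_i\,.$$
In particular $|w_i|\le2$.

Suppose that $w_{i-1}$ is given, and let $p$ be a retained point of color $i$. In the radial gauge on $D(p,2/L)$ we have $|A|\le CL$. So $w_{i-1}$ becomes a map to $\C^2=\R^4$ with Lipschitz constant at most $C(\Lambda_{i-1}+1)L$. For $0<\rho\le1$, the image of $D(p,1/L)$ is covered by $C'\rho^{-3}$ balls of radius $\rho$, and its $\rho$-neighborhood has volume at most $C''\rho$. Here $C'$ and $C''$ depend only on $M$ and $\Lambda_{i-1}$. Choose $c_i\le c_{i-1}/2$ so that $C''c_i$ is smaller than the volume of a ball of radius $c_{i-1}/2$ in $\R^4$. Then there is $e_p\in\C^2$ with $|e_p|\le c_{i-1}/2$ and $|w_{i-1}-e_p|\ge c_i$ on $D(p,1/L)$.

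Let $\chi_p\in C_c^\infty(D(p,2/L);[0,1])$ equal $1$ on $D(p,1/L)$, with $|d\chi_p|\le2L$. We put $w_i=w_{i-1}-\sum_p\chi_pe_p$, summing over the retained points of color $i$. On $X_{i-1}$ we have $|w_i|\ge c_{i-1}/2\ge c_i$, and $|\nabla(\chi_pe_p)|\le CL$. So $w_i$ has the required properties.

We take $z=w_k/|w_k|$. If $|w|=1$ on $D(x,3/L)$, then $x$ lies in no retained ball $D(p,2/L)$, and $z(x)=w(x)$.
\end{proof}

\subsection{Construction of the maps}

\begin{prop}\label{prop-construct}
Let $\beta$ be a smooth closed two-form with $\|\beta\|_\infty<\sigma$. Let $L_j\to\infty$, and let $\xi_j\in H^2(M;\Z)$ satisfy $L_j^{-2}\xi_j\to[\beta]$ in $H^2(M;\R)$. Then, for large $j$, there are smooth maps $f_j:M\to S^2$ such that
$$\Lip f_j\le L_j\,,\qquad\xi(f_j)=\xi_j\,,\qquad L_j^{-2}f_j^*\omega\wto\beta\,.$$
\end{prop}
\begin{proof}
Let $t=(\|\beta\|_\infty/\sigma)^{1/2}<1$, and fix $\eps\in(0,1)$ such that
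\begin{equation}\label{eq-eps}
(1+\eps)^2t\le1\,,\qquad2C_*\eps\le1\,.
\end{equation}
Lemma~\ref{lem-compress} provides $r_0$ and, for small $s$, a map $\Phi$ and a set $Z$. Put $r=r_0s$, and let $Z^a$ be the $r$-components of $Z$. We drop the index $j$. The constants $C$ depend only on $M$ and $\beta$, and the symbol $o(\cdot)$ refers to $L\to\infty$ with $s$ fixed.

\medskip
{\it Step~1. The local maps.}
Let $E$ be a Hermitian line bundle with $c_1(E)=\xi$. It has a unitary connection $\nabla$ whose curvature $B$ is the sum of $L^2\beta$ and a harmonic form. By the assumption on $\xi$,
\begin{equation}\label{eq-B}
\|B-L^2\beta\|_\infty=o(L^2)\,.
\end{equation}
Choose $y_a\in Z^a$. The ball $D_a=D(y_a,2s)$ contains the $r$-neighborhood of $Z^a$. Take normal coordinates on $D_a$ in which $\beta(y_a)=b_a\,dx_1\wedge dx_2$, with $0\le b_a\le t^2\sigma$. Define $u_a(x)=v_L(x_1,x_2)$, where $v_L$ is given by Lemma~\ref{lem-planar} with $b=b_a$. If $s$ is small, then
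\begin{equation}\label{eq-ua}
|du_a|\le(1+\eps)tL\le L\quad\text{on }D_a\,.
\end{equation}
The closed form $b_aL^2\,dx_1\wedge dx_2-B$ is bounded on $D_a$ by $(Cs+o(1))L^2$. We add its radial primitive to the form $\mu_L$ of Lemma~\ref{lem-planar}. This gives a smooth one-form $\theta_a$ on $D_a$ with
\begin{equation}\label{eq-theta}
d\theta_a=u_a^*\omega-B\,,\qquad|\theta_a|\le(Cs^2+o(1))L^2\,.
\end{equation}

\medskip
{\it Step~2. An adapted connection.}
Let $V_a$ be the open $r/4$-neighborhood of $Z^a$. Choose a smooth cut-off $\chi_a$, with values in $[0,1]$, that equals $1$ on $V_a$, is supported in the open $r/2$-neighborhood of $Z^a$, and satisfies $|d\chi_a|\le8/r$. These cut-offs have disjoint supports. Put
$$\Theta=\sum_a\chi_a\theta_a\,,\qquad\nabla'=\nabla-2\pi i\Theta\,.$$
The curvature of $\nabla'$ is $B'=B+d\Theta$. On the support of $\chi_a$ it equals
$$(1-\chi_a)B+\chi_a\,u_a^*\omega+d\chi_a\wedge\theta_a\,.$$
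By \eqref{eq-B}--\eqref{eq-theta}, we have everywhere
$$|B'|\le\Big(\frac1{4\pi}+\frac{Cs}{r_0}+o(1)\Big)L^2\,.$$
Since $r_0$ is independent of $s$, it follows that $|B'|\le L^2$ when $s$ is small and $L$ is large.

\medskip
{\it Step~3. A global map with a larger Lipschitz constant.}
Trivialize $E$ over $D_a$ and write $\nabla-2\pi i\theta_a=d-2\pi iA_a$. Then $dA_a=u_a^*\omega$. Lift $u_a$ to a map $\tilde z_a:D_a\to S^3$. The form $\tilde z_a^*\vartheta-A_a$ is closed, so it equals $d\varphi_a$ for some function $\varphi_a$. The lift $z_a=e^{-2\pi i\varphi_a}\tilde z_a$ satisfies $z_a^*\vartheta=A_a$. Hence $(d-2\pi iA_a)z_a$ is the component of $dz_a$ orthogonal to the fibers of $\Pi$. In particular,
$$|\nabla'z_a|=\tfrac12|du_a|\le L/2\quad\text{on }V_a\,.$$
Multiply each $z_a$ by a cut-off that is independent of $L$, is supported in $V_a$, and equals $1$ on the $r/8$-neighborhood of $Z^a$. The sum is a section $w$ of $E\oplus E$ with $|w|\le1$ and, for large $L$, $|\nabla'w|\le L$.

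Apply Lemma~\ref{lem-zeros} to $\nabla'$ and $w$, and let $F=[z]$. For large $L$, we have $F=u_a$ near $Z^a$. By \eqref{eq-section} and \eqref{eq-theta},
\begin{equation}\label{eq-F}
\xi(F)=\xi\,,\qquad|dF|\le2C_*L\,,\qquad F^*\omega=B+d\gamma\,,
\end{equation}
where $\gamma=\Theta+\frac1{2\pi}\IM\langle z,\nabla'z\rangle$ satisfies $|\gamma|\le(Cs^2+o(1))L^2$.

\medskip
{\it Step~4. Restoring the Lipschitz constant.}
Let $f=F\circ\Phi$. If $\Phi(x)\in Z$, then $|df(x)|\le(1+\eps)^2tL$ by \eqref{eq-ua}. If $\Phi(x)\notin Z$, then $|df(x)|\le2C_*\eps L$ by \eqref{eq-F}. In view of \eqref{eq-eps}, $\Lip f\le L$.

The geodesic homotopy from the identity to $\Phi$ has speed at most $s$, and its derivative in $x$ is bounded by $C$. Hence $\xi(f)=\xi$, and $\Phi^*\beta-\beta$ has a primitive bounded by $Cs$. Together with \eqref{eq-B} and \eqref{eq-F}, this gives a one-form $\gamma'$ such that
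$$\|L^{-2}f^*\omega-\beta-d\gamma'\|_\infty=o(1)\,,\qquad\|\gamma'\|_\infty\le Cs+o(1)\,.$$
We now let $s=s_j$ tend to zero sufficiently slowly. Then $L_j^{-2}f_j^*\omega\to\beta$ in the sense of distributions. These forms are bounded by $1/4\pi$, so the convergence is weak-$*$.
\end{proof}

To reach a prescribed homotopy class, we still have to correct the Hopf invariant. For this, Gromov's non-sharp construction \cite{Gr78} is enough.

\begin{lem}\label{lem-bubble}
For every $t\in(0,1)$ there is $c_t>0$ such that, if $\Lip f\le tL$ and $|n|\le c_tL^4$, then $[f]+n$ has an $L$-Lipschitz representative.
\end{lem}
\begin{proof}
In normal coordinates on a ball of radius $\rho$, put
$$\Psi(x)=\frac{\max(|x|-\kappa\rho,0)}{1-\kappa}\,\frac{x}{|x|}\,,$$
and extend $\Psi$ by the identity. For small $\kappa$ and $\rho$, depending on $t$, this map is $t^{-1}$-Lipschitz and homotopic to the identity. So $f\circ\Psi$ is $L$-Lipschitz, and it takes a constant value $p$ on a ball $D$ that depends only on $t$.

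Fix a smooth map $g:\R^3\to S^2$ of Hopf invariant one that equals $p$ outside the unit ball. For $k\ge1$, wrap $k$ disjoint discs of radius $ck^{-1/2}$ in $S^2\setminus\{p\}$ around the sphere, and send the rest to $p$. This gives a map $S_k:S^2\to S^2$ of degree $k$ with $S_k(p)=p$ and $\Lip S_k\le Ck^{1/2}$. The map $S_k\circ g$ has Hopf invariant $k^2$.

Write $|n|$ as a sum of at most four positive squares $k_i^2$. Insert rescaled copies of the maps $S_{k_i}\circ g$, reflected if $n<0$, in four fixed disjoint balls of $D$. The new map represents $[f]+n$. Its Lipschitz constant on $D$ is at most $C_t|n|^{1/4}$, which is at most $L$ if $c_t$ is small.
\end{proof}

\section{Proof of main theorems}\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{thm-weak}]
Proposition~\ref{prop-slice} shows that (1) implies (2). If $\beta$ is smooth and closed with $\|\beta\|_\infty<\sigma$, then (1) follows from Proposition~\ref{prop-construct}, on taking for $\xi_j$ an integral class nearest to $L_j^2[\beta]$. By Lemma~\ref{lem-hel}, such forms are weak-$*$ dense among those satisfying (2). The weak-$*$ topology is metrizable on bounded sets, so a diagonal argument finishes the proof.
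\end{proof}

The other two theorems share the following step.

\begin{lem}\label{lem-realize}
Let $L_j\to\infty$, let $g_j:M\to S^2$ be continuous, and put $\xi_j=\xi(g_j)$. Suppose that one of the following holds.
\begin{enumerate}
\item $\xi_j\in T$ for all $j$, and $L_j^{-4}H(g_j)\to\mu\in(-\sigma^2h_-,\sigma^2h_+)$.
\item $\xi_j\notin T$ for all $j$, and $L_j^{-2}\xi_j\to\xi_\infty$ in $H^2(M;\R)$, with $\|\xi_\infty\|<\sigma$.
\end{enumerate}
Then, for large $j$, $g_j$ is homotopic to an $L_j$-Lipschitz map.
\end{lem}
\begin{proof}
By Lemma~\ref{lem-hel} and scaling, there is a smooth closed form $\beta$ with $\|\beta\|_\infty<\sigma$ that is exact with $\Hel(\beta)=\mu$ in case (1), and represents $\xi_\infty$ in case (2). Choose $t<1$ with $\|\beta\|_\infty<t^2\sigma$. Apply Proposition~\ref{prop-construct} to $t^{-2}\beta$ and the sequence $tL_j$. We obtain maps $f_j$ with $\Lip f_j\le tL_j$, $\xi(f_j)=\xi_j$ and $L_j^{-2}f_j^*\omega\wto\beta$.

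By Theorem~\ref{thm-pont}, $[g_j]=[f_j]+n_j$ for some integers $n_j$. In case (1), $n_j=H(g_j)-H(f_j)=o(L_j^4)$ by Lemma~\ref{lem-hel}. In case (2), we can take $|n_j|\le d(\xi_j)\le CL_j^2$. In both cases Lemma~\ref{lem-bubble} applies for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hopf}]
If the second assertion failed along a sequence $L_j\to\infty$, a subsequence would contradict case (1) of Lemma~\ref{lem-realize}. The values of $H$ on the maps with $\xi(f)=\xi$ fill a coset of $\Z$. So the second assertion gives the lower bound in the first one. The upper bound is contained in Corollary~\ref{cor-upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-count}]
Write $N(L)=N_0(L)+N_1(L)$, where $N_0$ counts the classes with $\xi(f)\in T$. By Theorems~\ref{thm-hopf} and~\ref{thm-pont},
\begin{equation}\label{eq-N0}
N_0(L)\sim|T|\,(h_++h_-)\,\sigma^2L^4\,.
\end{equation}
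If $b_1=0$, there is nothing more to prove. Suppose that $b_1\ge1$, and define
$$S(R)=\sum_{\xi\in\Gamma,\ 0<\|\xi\|\le R}d(\xi)\,.$$
Above each nonzero $\xi\in\Gamma$ there are exactly $2|T|\,d(\xi)$ homotopy classes. Fix $\eta\in(0,\sigma)$. By compactness and case (2) of Lemma~\ref{lem-realize}, all these classes have $L$-Lipschitz representatives if $L$ is large and $\|\xi\|\le(\sigma-\eta)L^2$. By Corollary~\ref{cor-upper}, none of them does if $\|\xi\|>(\sigma+\eta)L^2$. Hence, for large $L$,
\begin{equation}\label{eq-N1}
2|T|\,S\big((\sigma-\eta)L^2\big)\le N_1(L)\le2|T|\,S\big((\sigma+\eta)L^2\big)\,.
\end{equation}

It remains to estimate $S(R)$. If $b_1=1$, the unit ball is $[-v/2,v/2]$, so
$$S(R)=2\sum_{1\le k\le vR/2}k\sim\tfrac14v^2R^2\,.$$
Let $b_1\ge2$, and let $\rho_0$ be the smallest norm of a nonzero element of $\Gamma$. For $\rho\ge\rho_0$, the number of nonzero $\xi\in\Gamma$ with $\|\xi\|\le\rho$ is $v\rho^{b_1}+O(\rho^{b_1-1})$. With $\varphi$ denoting Euler's function, we have $d(\xi)=\sum_{k\mid d(\xi)}\varphi(k)$. Therefore
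$$S(R)=\sum_{k\le R/\rho_0}\varphi(k)\Big(v\,\frac{R^{b_1}}{k^{b_1}}+O\Big(\frac{R^{b_1-1}}{k^{b_1-1}}\Big)\Big)\,.$$
The error terms add up to $O(R^2)$ if $b_1=2$, and to $o(R^{b_1})$ if $b_1\ge3$. We use the classical formulas
$$\sum_{k\le x}\frac{\varphi(k)}{k^2}=\frac6{\pi^2}\log x+O(1)\,,\qquad\sum_{k\ge1}\frac{\varphi(k)}{k^{b}}=\frac{\zeta(b-1)}{\zeta(b)}\quad(b>2)\,.$$
They give
$$S(R)\sim\frac6{\pi^2}\,vR^2\log R\quad\text{if }b_1=2\,,\qquad S(R)\sim\frac{\zeta(b_1-1)}{\zeta(b_1)}\,vR^{b_1}\quad\text{if }b_1\ge3\,.$$
We substitute these asymptotics in \eqref{eq-N1}, let $\eta\to0$, and add \eqref{eq-N0}. The term $N_0$ is negligible when $b_1\ge2$, and the four formulas follow.
\end{proof}

\section{Additional results}\label{sec-add}

\subsection{Surfaces}
We check that $\sigma$ is also the constant in the problem of the largest degree, studied in \cite[Chapter~2]{Gr99}.

\begin{cor}\label{cor-degree}
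Let $\Sigma$ be a closed, connected and oriented Riemannian surface of area $|\Sigma|$. The largest degree of an $L$-Lipschitz map $\Sigma\to S^2$ is $(\sigma+o(1))|\Sigma|L^2$ as $L\to\infty$.
\end{cor}
\begin{proof}
Let $M=\Sigma\times S^1$, and let $\xi_0$ be the pull-back of the generator of $H^2(\Sigma;\Z)$. Integration over the slices $\Sigma\times\{x\}$ shows that $\|\xi_0\|=1/|\Sigma|$. The upper bound follows from Corollary~\ref{cor-upper}, applied to maps that factor through $\Sigma$.

For the lower bound, let $0<b<\sigma$. Apply Proposition~\ref{prop-construct} with $\beta$ equal to $b$ times the area form of $\Sigma$, and $\xi_j=\lfloor b|\Sigma|L_j^2\rfloor\xi_0$. The restriction of $f_j$ to a slice has degree $\lfloor b|\Sigma|L_j^2\rfloor$.
\end{proof}

\subsection{The round sphere}

\begin{cor}
Let $M$ be the unit sphere $S^3$.
\begin{enumerate}
\item The least Lipschitz constant of a map with Hopf invariant $n$ is $(1+o(1))(\pi\sigma)^{-1/2}|n|^{1/4}$ as $|n|\to\infty$.
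\item The largest Hopf invariant of an $L$-Lipschitz map is $(\pi^2\sigma^2+o(1))L^4$. This value is reached, to leading order, by maps of the form $g\circ\Pi$ with $g:S^2\to S^2$.
\item Let $f_j$ be smooth, with $\Lip f_j\le L_j\to\infty$ and $L_j^{-4}H(f_j)\to\pi^2\sigma^2$. Then, along a subsequence and for some $O\in SO(4)$,
$$L_j^{-2}f_j^*\omega\wto\pi\sigma\,(\Pi\circ O)^*\omega\,.$$
\end{enumerate}
\end{cor}
\begin{proof}
We recall the spectrum of the operator $d*$ on exact two-forms of $S^3$. It consists of the integers of absolute value at least $2$. The eigenspace for the eigenvalue $2$ consists of the multiples of the forms $(\Pi\circ O)^*\omega$, $O\in SO(4)$. These forms have constant norm $1/\pi$ and helicity one. Hence, for every bounded exact form $\beta$,
$$\Hel(\beta)\le\tfrac12\|\beta\|_{L^2}^2\le\pi^2\|\beta\|_\infty^2\,,$$
with equality throughout exactly on this eigenspace. Thus $h_+=\pi^2$, and $h_-=\pi^2$ by reflection. Theorem~\ref{thm-hopf} now gives (1) and the first assertion of (2).

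By Corollary~\ref{cor-degree}, there are $L/2$-Lipschitz maps $g:S^2\to S^2$ of degree $(\pi\sigma+o(1))L^2$. Then $\Lip(g\circ\Pi)\le L$ and $H(g\circ\Pi)=(\deg g)^2$, which completes (2).

In (3), let $\beta$ be a weak-$*$ limit point of $L_j^{-2}f_j^*\omega$. Proposition~\ref{prop-slice} and Lemma~\ref{lem-hel} give $\|\beta\|_\infty\le\sigma$ and $\Hel(\beta)=\pi^2\sigma^2$. So equality holds above, and $\beta$ has the stated form.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei, D. Preiss. Differentiability of Lipschitz functions, structure of null sets, and other problems. Proceedings of the International Congress of Mathematicians, Hyderabad, 2010.

\bibitem{Ar} V. I. Arnold. The asymptotic Hopf invariant and its applications. Selecta Math. Soviet. {\bf 5} (1986).

\bibitem{AK} D. Auckly, L. Kapitanski. The Pontrjagin-Hopf invariants for Sobolev maps. arXiv:0711.0546.

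\bibitem{Ba} D. Bate. Purely unrectifiable metric spaces and perturbations of Lipschitz functions. Acta Math. {\bf 224} (2020).

\bibitem{BD} G. Bell, A. Dranishnikov. On asymptotic dimension of groups. Algebr. Geom. Topol. {\bf 1} (2001).

\bibitem{BM} A. Berdnikov, F. Manin. Scalable spaces. Invent. Math. {\bf 229} (2022).

\bibitem{CRS} M. Cencelj, D. Repov\v s, M. Skopenkov. Classification of framed links in 3-manifolds. arXiv:0705.4166.

\bibitem{CDMW} G. R. Chambers, D. Dotterrer, F. Manin, S. Weinberger. Quantitative null-cobordism. J. Amer. Math. Soc. {\bf 31} (2018).

\bibitem{DGS} D. DeTurck, H. Gluck, P. Storm. Lipschitz minimality of Hopf fibrations and Hopf vector fields. arXiv:1009.5439.

\bibitem{Do} S. K. Donaldson. Symplectic submanifolds and almost-complex geometry. J. Differential Geom. {\bf 44} (1996).

\bibitem{FK} S. Fournais, A. Kachmar. The ground state energy of the three dimensional Ginzburg-Landau functional. Part I: Bulk regime. Comm. Partial Differential Equations {\bf 38} (2013).

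\bibitem{Gr78} M. Gromov. Homotopical effects of dilatation. J. Differential Geom. {\bf 13} (1978), 303--310.

\bibitem{Gr99} M. Gromov. Metric Structures for Riemannian and Non-Riemannian Spaces. Progress in Mathematics 152, Birkh\"auser, 1999.

\bibitem{Gu1} L. Guth. Isoperimetric inequalities and rational homotopy invariants. arXiv:0802.3550.

\bibitem{Gu2} L. Guth. The Hopf invariant and simplex straightening. arXiv:0709.1247.

\bibitem{Ma} F. Manin. Plato's cave and differential forms. Geom. Topol. {\bf 23} (2019).

\bibitem{MW} F. Manin, S. Weinberger. Integral and rational mapping classes. Duke Math. J. {\bf 169} (2020).

\bibitem{Pa} P. Pansu. Th\'eorie de l'homotopie quantitative. S\'eminaire Bourbaki, expos\'e 1232 (2025). arXiv:2503.20335.

\bibitem{Po} L. Pontryagin. A classification of mappings of the three-dimensional complex into the two-dimensional sphere. Mat. Sbornik {\bf 9} (1941).

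\end{thebibliography}

\end{document}
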